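\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,tikz}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newcommand{\SP}{\vspace{0.2cm}\par}
\newcommand{\DP}{\textsc{Disjoint Paths}}
\newcommand{\PDP}{\textsc{Planar Disjoint Paths}}

\begin{document}

\title[Lower bounds for disjoint paths in planar graphs]{Optimal and near-optimal lower bounds\\ for disjoint paths in planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The number of non-crossing partitions on a fixed surface is single-exponential, and this yields single-exponential algorithms for many connectivity problems on embedded graphs. We show that the \DP{} problem has no such algorithm, even in the plane. Under the Exponential Time Hypothesis, the problem with $k$ pairs of terminals on an $n$-vertex planar graph cannot be solved in time $2^{o(k^2/\log k)}n^{O(1)}$. Hence the known $2^{O(k^2)}n$ algorithm is optimal up to a logarithmic factor in the exponent. Nor can the problem be solved in time $2^{o(w\log w)}n^{O(1)}$ on planar graphs of pathwidth $w$. This bound is tight and answers a question of Baste and Sau. Both proofs store integers as positions in a bundle of parallel paths.
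\end{abstract}

\section{Introduction}\label{sec:intro}

Disjoint connected sets drawn in a disk induce a \emph{non-crossing partition} of the points where they touch the boundary. On $w$ points there are fewer than $4^w$ such partitions, whereas the number of all partitions is $2^{\Theta(w\log w)}$. Ru\'e, Sau, and Thilikos~\cite{RSTenum} proved that the growth rate $4$ persists on every fixed surface with boundary. Their motivation was algorithmic: the bound controls the tables of dynamic programming, so that many connectivity problems on embedded graphs of branchwidth $w$ can be solved in time $2^{O(w)}n^{O(1)}$~\cite{DPBF,RSTalgo}. This paper determines how far planarity helps for the basic problem in which the connections are prescribed.

\SP
\paragraph{\textbf{Disjoint paths in planar graphs.}}
In the \DP{} problem we are given an $n$-vertex graph and $k$ pairs of terminals, and we ask for $k$ vertex-disjoint paths joining these pairs. Its restriction to planar graphs, \PDP, is \textsc{NP}-hard~\cite{Lynch}. It has been studied for two parameters.

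The first is $k$. Robertson and Seymour~\cite{RS} gave an algorithm running in time $f(k)n^3$ on all graphs. For planar graphs, Schrijver~\cite{Sch94} obtained time $n^{O(k)}$, and Adler et al.~\cite{AKKLST} time $2^{2^{O(k)}}n^{O(1)}$. Lokshtanov, Misra, Pilipczuk, Saurabh, and Zehavi~\cite{LMPSZ} reached $2^{O(k^2)}n^{O(1)}$, and Cho, Oh, and Oh~\cite{COO} made the dependence on $n$ linear. W{\l}odarczyk and Zehavi~\cite{WZ} ruled out polynomial kernels under a standard assumption. To our knowledge, no earlier lower bound excludes running time $2^{O(k)}n^{O(1)}$.

The second is the treewidth $w$. Scheffler~\cite{Scheffler} solved \DP{} in time $2^{O(w\log w)}n$, and Lokshtanov, Marx, and Saurabh~\cite{LMS} showed that this is optimal for general graphs under the Exponential Time Hypothesis (ETH). Baste and Sau~\cite{BS} proved the same lower bound for a colored variant in planar graphs. For \PDP{} itself they excluded time $2^{o(w)}n^{O(1)}$, and asked whether time $2^{O(w)}n^{O(1)}$ is possible.

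\SP
\paragraph{\textbf{Our results and techniques.}}
We prove that, unless the ETH fails, \PDP{} cannot be solved in time
\begin{equation}\label{eq:main1}
2^{o(k^2/\log k)}\cdot n^{o(k/\log k)}
\end{equation}
(Theorem~\ref{thm:k}), nor in time
\begin{equation}\label{eq:main2}
2^{o(w\log w)}\cdot n^{O(1)},
\end{equation}
where $w$ is the pathwidth of the input graph (Theorem~\ref{thm:w}). Bound~\eqref{eq:main2} is tight. Bound~\eqref{eq:main1} matches both $2^{O(k^2)}$ and $n^{O(k)}$ up to a factor $\log k$ in the exponent, a factor that we do not remove.

The proof of~\eqref{eq:main1} has three steps. At the topological level, we use $O(k)$ pairs of terminals to force a bundle of $2^{\Theta(k)}$ parallel subpaths. One more path can be slipped into this bundle, and its position stores $\Theta(k)$ bits. Because the bundle is made by folding, a constant number of further terminals can confine this position to a Cantor-like set. At the metric level, we impose a linear inequality between positions by limiting the crossings with a spiral curve. The number of terminals needed does not depend on the coefficients. At the arithmetic level, we encode \textsc{3-Sat} by few linear equations over the Cantor-like set. The same gadgets give~\eqref{eq:main2}.

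Several ingredients have precedents. Our folds are a variant of the construction by which Adler and Krause~\cite{AK} force exponentially many parallel subpaths. W{\l}odarczyk and Zehavi~\cite{WZ}, whose reduction is the closest to ours, used that construction to simulate demands written in binary. Crossing conditions along curves underlie Schrijver's homotopic routing~\cite{Sch91}. Permuting bits by word operations along a Bene\v{s} network is classical~\cite[Section~7.1.3]{Knuth}. The logarithmic loss that it causes is of the kind found by Marx~\cite{Marx}; see also~\cite{CDNW}.

\SP
\paragraph{\textbf{Application to dynamic programming on surfaces.}}
Many problems first treated with non-crossing partitions were later solved in single-exponential time on all graphs of small treewidth~\cite{CutCount,BCKN}. For \DP{} this is impossible by~\cite{LMS}, which left planarity as the natural hope. Pathwidth bounds treewidth and branchwidth from above, up to an additive constant, and planar graphs embed in every surface. So~\eqref{eq:main2} shows that, under the ETH, no decomposition brings \DP{} within the single-exponential framework of~\cite{RSTalgo}, on any surface. The reason is that terminals lying away from a separator can reach it in any order, and this order can be tested repeatedly.

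\SP
\paragraph{\textbf{Outline of the paper.}}
Section~\ref{sec:prelim} collects the results that we quote and two elementary tools. The gadgets are built in Section~\ref{sec:gadgets}. We prove~\eqref{eq:main1} in Section~\ref{sec:k} and~\eqref{eq:main2} in Section~\ref{sec:w}.

\section{Background and definitions}\label{sec:prelim}

Subsection~\ref{sub:known} fixes the terminology and states the known results that we use. In Subsections~\ref{sub:way} and~\ref{sub:fence} we introduce a more convenient language for describing planar instances.

\subsection{Disjoint paths and complexity assumptions}\label{sub:known}
A pair of terminals is called a \emph{request}. A \emph{solution} is a family of pairwise vertex-disjoint paths, one for each request. We write $[\kappa]=\{1,\dots,\kappa\}$.

By the Sparsification Lemma~\cite{IPZ}, the ETH implies that \textsc{3-Sat} on formulas with $N$ clauses cannot be solved in time $2^{o(N)}$. We also need the following consequence of the ETH. It is the theorem on \textsc{$k\times k$ Permutation Clique} in~\cite{LMS}, applied to the complement graph.

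\begin{prop}\label{prop:LMS}
Unless the ETH fails, the following problem cannot be solved in time $2^{o(\kappa\log\kappa)}$: given a graph $F$ on $[\kappa]\times[\kappa]$, decide whether $\{(i,r_i):i\in[\kappa]\}$ is an independent set of $F$ for some permutation $(r_1,\dots,r_\kappa)$ of $[\kappa]$.
\end{prop}

A permutation of $\{0,\dots,2^a-1\}$ is a \emph{stage} if it is a product of disjoint transpositions, each exchanging two numbers that differ in only one binary digit, the same digit for all the transpositions.

\begin{prop}[\cite{Benes,Waksman}]\label{prop:benes}
Every permutation of $\{0,\dots,2^a-1\}$, $a\ge1$, is a product of $2a-1$ stages, which can be found in time polynomial in $2^a$.
\end{prop}

Finally, a planar graph on $\nu$ vertices has pathwidth $O(\sqrt{\nu})$; see~\cite{Bod}.

\subsection{Waypoints}\label{sub:way}
We allow a request to carry a list of \emph{waypoints}, which its path must visit in the given order. A waypoint is a non-terminal vertex of degree two whose neighbors are neither terminals nor waypoints. It appears in only one list.

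\begin{lemma}\label{lem:way}
A planar instance with $k$ requests and $k'$ waypoints can be transformed in polynomial time into an equivalent instance of \PDP{} with $k+k'$ requests. The number of vertices and the bags of a path decomposition at most double in size.
\end{lemma}

\begin{proof}
Replace each waypoint $v$ by two vertices $v',v''$, both adjacent to the two neighbors of $v$. This preserves planarity. Replace a request $(s,t)$ with waypoints $v_1,\dots,v_q$ by the requests $(s,v_1'),(v_1'',v_2'),\dots,(v_q'',t)$. In a solution of the new instance, the paths ending at $v'$ and $v''$ use different neighbors of $v$, so they can be joined through $v$. The converse is clear.
\end{proof}

\subsection{Fences}\label{sub:fence}
A \emph{fence} is a connected plane graph $H$, drawn in a rectangle and containing its boundary, together with finitely many points called \emph{gates} in the interiors of its edges.

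We associate a plane graph $G(H)$ with $H$. Its vertices include the gates. Suppose that the boundary walk of a bounded face of $H$ meets gates $g$ times; a gate with this face on both sides is met twice. We draw a $g\times g$ grid inside the face, and join the $g$ vertices of its first row to these occurrences of gates, in order.

The number of vertices of $G(H)$ is at most quadratic in the number of gates. A gate on the boundary of the rectangle has degree one, and any other gate has degree two. A path of $G(H)$ meets $H$ only in gates, and it crosses $H$ at each of them other than its ends. The converse also holds.

\begin{lemma}\label{lem:fence}
Consider disjoint polygonal arcs in the rectangle, with gates as ends, that meet $H$ only in gates and cross $H$ at each of them other than their ends. Then $G(H)$ contains disjoint paths that visit the same sequences of gates.
\end{lemma}

\begin{proof}
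A bounded face of $H$ is an open disk. Hence the pieces of the arcs inside it form a non-crossing partial matching of the occurrences $1,\dots,g$. Route a pair $i<j$ along column $i$ of the grid to row $j-i$, along this row to column $j$, and back along column $j$. Nested pairs and disjoint pairs receive disjoint paths.
\end{proof}

To apply the lemma we may redraw $H$ by a homeomorphism and slide the gates along their edges. So it suffices to draw arcs that cross no edge more often than it has gates, and that use the terminals and waypoints as prescribed.

\section{Bundles of parallel paths}\label{sec:gadgets}

This section contains all the topology of the paper. In Subsection~\ref{sub:window} we explain how instances are assembled. Subsection~\ref{sub:fold} shows how to force a bundle of paths, and Subsection~\ref{sub:float} how to add a path in a variable position. In Subsection~\ref{sub:rope} we impose linear inequalities on these positions.

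\subsection{Windows and words}\label{sub:window}
A \emph{window of width $W$} is a rectangle with $W$ vertices, called \emph{ports}, on each vertical side. The graph meets the boundary of a window only in its ports. We build an instance by starting with an empty window of width $0$ and repeatedly filling an empty window with a \emph{gadget}. A gadget is a plane graph that may contain new requests, new waypoints, and smaller empty windows. In the end, each port has exactly one incident edge inside its window.

A solution \emph{traverses} a window of width $W$ if it contains $W$ disjoint subpaths inside the window, each joining a left port to a right port. These subpaths are the \emph{strands}. By planarity, a strand joins the $p$-th port from the bottom on the left to the $p$-th port on the right; we call $p$ its \emph{rank}. The strands use all the ports. Therefore a request created before the window is filled meets it only in strands, and the path of a request with terminals in its interior never leaves it. The \emph{word} of the window lists, from bottom to top, the requests to which the strands belong. A request may appear many times in it.

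Let $u$ be a word and $\mathcal U$ a set of words. A gadget with one inner window \emph{turns $u$ into $\mathcal U$} if the following hold.
\begin{enumerate}
\item[(i)] However the inner window is filled, a solution that traverses the outer window with word $u$ traverses the inner window with a word in $\mathcal U$.
\item[(ii)] For each $u'\in\mathcal U$, any strands of the inner window can be completed inside the gadget to strands of the outer window and paths for the new requests. This can be done so that, when the outer word is $u$, the inner word is $u'$ and each new waypoint is visited by its request.
\end{enumerate}
We use (i) from the outside in to analyze a solution, and (ii) from the inside out to construct one. Every request in our instances will either have at most one waypoint, or have at most one strand in each window. In the second case its waypoints are listed from left to right, which is the order in which our constructions visit them.

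We may also \emph{split} a window of width $W$ into two, by a vertical line with $W$ ports. Each strand must cross this line, so it uses exactly one of its ports. Hence both halves are traversed, with the same word.

\subsection{Insertions and folds}\label{sub:fold}
An \emph{insertion} at rank $p$ has an inner window of width $W+1$. Its two ports of rank $p$ are the terminals of a new request. Its other ports are joined by edges, in order, to the outer ports on the same side. The outer strands use all these edges. So the gadget turns a word into the word with the new request inserted at rank $p$.

A \emph{fold} acts on the $s\geq0$ consecutive ranks $a+1,\dots,a+s$. Its inner window has width $W+2s+2$. On each side, the inner ports form the following groups, from bottom to top:
\[
a\text{ lower ports},\quad B_1,\quad \alpha,\quad B_2,\quad \beta,\quad B_3,\quad W-a-s\text{ upper ports}.
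\]
Here each $B_i$ has $s$ ports, and $\alpha$ and $\beta$ are single ports. On the left, the outer ports are joined in order to the lower ports, $B_1$, and the upper ports. On the right, they are joined in order to the lower ports, $B_3$, and the upper ports. We add $s$ nested edges between $B_1$ and $B_2$ on the right, called the \emph{right arcs}, and $s$ nested edges between $B_2$ and $B_3$ on the left, called the \emph{left arcs}. The two ports $\alpha$ form a new request, also called $\alpha$, and likewise for $\beta$. See Figure~\ref{fig:gadgets}.

\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}[scale=0.9]
\draw[dashed] (0.4,0) rectangle (5.6,3);
\draw[dashed] (2,0.2) rectangle (4,2.8);
\draw[line width=2.2pt] (0.4,0.5)--(4,0.5) arc(-90:90:0.5)--(2,1.5) arc(270:90:0.5)--(5.6,2.5);
\draw (2,1)--(4,1); \draw (2,2)--(4,2);
\foreach \x in {2,4} \foreach \y in {1,2} \fill (\x,\y) circle (2pt);
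\node at (3,1.17) {\small$\alpha$}; \node at (3,2.2) {\small$\beta$};
\begin{scope}[shift={(7,0)},xscale=0.75]
\draw[dashed] (0,0) rectangle (8,3);
\foreach \y in {0.6,2,2.55} \draw[gray] (0,\y)--(8,\y);
\node[right] at (8,0.6) {\small$Q$};
\node[right] at (8,2) {\small$P_1$};
\node[right] at (8,2.55) {\small$P_2$};
\draw[thick] (1,0)--(1,2.32)--(4,2.32)--(4,0.38)--(3,0.38)--(3,2.18)--(2,2.18)--(2,0.2)--(5,0.2)--(5,2.75)--(6,2.75)--(6,0.3)--(7,0.3)--(7,3);
\draw (0,1.3)--(7,1.3);
\foreach \x/\y in {2.5/2,3.5/0.6,5.5/2.55,6.5/0.6}
 {\draw (\x,1.3)--(\x,\y); \node at (\x,\y) {$\bullet$};}
\end{scope}
\end{tikzpicture}
\end{center}
\caption{Left: a fold, with the $s$ folded strands drawn as one thick line. Right: a rope (thick) with its crossbar and tethers, for $c_1=2$ and $c_2=1$. Only three strands are shown.}\label{fig:gadgets}
\end{figure}

\begin{lemma}\label{lem:fold}
Let $u,v,u'$ be words of lengths $a$, $s$, $W-a-s$, and let $\overline v$ be the reverse of $v$. The fold turns $u\,v\,u'$ into the single word $u\,v\,\alpha\,\overline v\,\beta\,v\,u'$.
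\end{lemma}

\begin{proof}
Property (ii) is immediate, so we prove (i). Call the outer strands of ranks $a+1,\dots,a+s$ \emph{folded}.

Consider the following curve. It starts on the outer left side, between the ranks $a+s$ and $a+s+1$, and goes to the left port $\alpha$ without crossing any edge. It follows the path of the request $\alpha$. It then crosses the right arcs, and no other edge, to reach the outer right side between the ranks $a$ and $a+1$. The ends of this curve alternate on the outer boundary with the ends of each folded strand. So each folded strand meets the curve, and it can do so only by using a right arc. By symmetry it also uses a left arc.

There are $s$ arcs of each kind. Hence each folded strand uses exactly one of each kind, and nothing else uses them. It follows that the paths of $\alpha$ and $\beta$ lie in the inner window, which they cut into three regions. A strand can change region only through an arc. A folded strand therefore crosses the lower region from left to right, takes a right arc, crosses the middle region, takes a left arc, and crosses the upper region. Every other strand crosses the inner window once. Nested arcs reverse the order, so the inner word is as stated.
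\end{proof}

Starting from an empty interval of ranks, and each time folding the whole interval obtained so far, $q$ folds create $3^q-1$ consecutive strands. This uses only $2q$ requests.

\subsection{Floating insertions}\label{sub:float}
In a \emph{floating insertion}, two vertical lines with $W+1$ ports each cut the window into a left rectangle, an inner window, and a right rectangle. In each side rectangle we place $G(H)$ for the following fence $H$. It consists of the boundary, whose gates are the ports, and a \emph{tether}, which is an edge from the bottom side to a leaf. The tether has $W+1$ gates. The last gates of the two tethers are the terminals of a new request $P$.

The insertion can be \emph{attached} to an earlier request $Z$. In this case we add one more gate on the left tether, just before the terminal, and make it a waypoint of $Z$.

\begin{lemma}\label{lem:float}
A floating insertion turns $u$ into the set of all words obtained by inserting $P$ once in $u$. If it is attached to $Z$, it turns $u$ into the set of those words in which $P$ is inserted next to an occurrence of $Z$.
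\end{lemma}

\begin{proof}
The $W$ outer strands and the path of $P$ must all cross both vertical lines, so each crosses each line once. Hence the inner window is traversed, and the old strands keep their order. In the attached case, the waypoint lies on a strand of $Z$. No path meets the tether strictly between the waypoint and the terminal. So no strand separates $P$ from that strand of $Z$. This proves (i).

For (ii) we use Lemma~\ref{lem:fence}. Draw the outer strands as horizontal lines at heights $1,\dots,W$, and $P$ as a horizontal segment at the desired height. Draw both tethers vertically up to the ends of this segment. This settles the unattached case. It also settles the case where $P$ lies just above a strand of $Z$, whose crossing with the left tether is then the waypoint. To put $P$ just below that strand, let the left tether rise just above it, move to the right, and come down through the waypoint to the terminal. In all cases at most $W$ further gates of a tether are used.
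\end{proof}

\subsection{Linear inequalities}\label{sub:rope}
The next gadget works like a block and tackle. A curve wound $c$ times around two waypoints is crossed $2c$ times by every strand that passes between them.

\begin{lemma}\label{lem:rope}
Let $c_1,\dots,c_t$ be positive integers with sum $C$. Let $b$, $\rho_0$, $W$, and $D\ge1$ be integers with
\[
43C^2D\leq\rho_0\leq W-43C^2D .
\]
Consider a window of width $W$ and requests $Q,Q',P_1,\dots,P_t$, where the $P_i$ need not be distinct. Call a word \emph{admissible} if each of these requests occurs in it exactly once, $Q$ has rank $1$, $Q'$ has rank $W$, and the rank $\rho_i$ of each $P_i$ satisfies $|\rho_i-\rho_0|\leq D$.

Then there is a gadget with $O(C^2W^2)$ vertices, $2t$ waypoints, no new request and no inner window, with the following property. Strands with a given admissible word can be routed in it, visiting their waypoints, if and only if
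\begin{equation}\label{eq:ineq}
\sum_{i=1}^t c_i\rho_i\leq b .
\end{equation}
The same holds with $\geq$ in place of $\leq$ in~\eqref{eq:ineq}.
\end{lemma}

\begin{proof}
Reflection in a horizontal line exchanges the two statements, so we treat~\eqref{eq:ineq}. Its left side is always within $CD$ of $C\rho_0$. We may therefore assume that $|b-C\rho_0|\leq CD+1$. Put $e=21C^2D$.

\SP\noindent\emph{The fence.}
We describe a drawing for any admissible ranks $\rho_1,\dots,\rho_t$. All these drawings are homeomorphic, so they define a single fence $H$, and the gadget is $G(H)$. The window is $[0,2C+2]\times[0,W+1]$, with ports at heights $1,\dots,W$.

Take vertical segments, called \emph{legs}, at abscissae $1,\dots,2C+1$. Put $s_i=2(c_1+\dots+c_{i-1})$. For $i\in[t]$ and $j\in[c_i]$, add two horizontal segments:
\begin{itemize}
\item a \emph{cap} of group $i$, joining the tops of the legs $s_i+j$ and $s_i+2c_i+1-j$, at a height strictly between $\rho_i$ and $\rho_i+1$;
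\item a \emph{cup} of group $i$, joining the bottoms of the legs $s_i+j+1$ and $s_i+2c_i+2-j$, at a height strictly between $0$ and $1$.
\end{itemize}
The caps of a group are nested, and so are its cups. Leg $1$ starts on the bottom side, and leg $2C+1$ ends on the top side. The result is a single simple curve, the \emph{rope}. Indeed, in group $i$ it visits the legs $s_i+j$ in the order $j=1,2c_i,3,2c_i-2,\dots,2c_i-1,2,2c_i+1$, alternating between caps and cups. See Figure~\ref{fig:gadgets}.

The \emph{crossbar} starts on the left side between the ports $e$ and $e+1$. It runs from left to right, above the cups and below the caps, meets each leg once, and ends on the last leg. It cuts the rope into $2C+2$ edges. We give $e$ gates to the first of these edges, $2(\rho_0-e)$ gates to each edge containing a cap, and $2e$ gates to each edge containing a cup. The last edge receives $W+2b-2C\rho_0-e$ gates; this number is nonnegative by our assumptions. In total, the rope has $W+2b$ gates.

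For each $i$, one tether rises from the crossbar inside the innermost cap of group $i$, and another descends inside its innermost cup. Each has $W$ gates. The last gate of the rising tether is a waypoint of $P_i$, and that of the descending tether is a waypoint of $Q$.

The crossbar now consists of at most $4C+1$ edges. We give each of them $4CD$ gates, for a total of at most $20C^2D$. The gates on the boundary are the ports. Altogether $H$ has $O(CW)$ gates.

\SP\noindent\emph{Necessity.}
Suppose that the strands are routed. Define the \emph{level} of a point not on a strand as the number of strands below it. Along $H$, the level changes by one at each gate used by a strand, and nowhere else. Crossing the strand of rank $p$ means passing between the levels $p-1$ and $p$.

The crossbar starts at level $e$, so its level stays between $C^2D$ and $41C^2D$. Since $\rho_i\geq42C^2D$, it meets neither the strand of $Q$ nor that of any $P_i$.

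Take an edge of the rope containing a cap of group $i$. Together with the part of the crossbar between its ends, it forms a simple closed curve around a waypoint of $P_i$. The strand of $P_i$ must enter this curve and cannot cross the crossbar, so it crosses that edge. Hence the edge has a point of level $\rho_i$. In the same way, using $Q$, every edge containing a cup has a point of level $0$.

The rope starts at level $0$, alternates between caps and cups, and ends at level $W$. So its level changes at least $W+2\sum c_i\rho_i$ times. As it has $W+2b$ gates, \eqref{eq:ineq} follows.

\SP\noindent\emph{Sufficiency.}
Assume~\eqref{eq:ineq}. Draw the strands as horizontal lines at heights $1,\dots,W$, and draw the rope as above. It remains to choose where the crossbar meets the legs.

Number the caps and the legs in their order along the rope. Put $\Delta_0=0$, and $\Delta_j=\Delta_{j-1}+2(\rho_i-\rho_0)$ if the $j$-th cap belongs to group $i$. Then $|\Delta_j|\leq2CD$. Let the crossbar start at height $e+\frac12$. Let it meet the $2j$-th leg, which descends, at height $e+\Delta_j+\frac12$, and the $(2j+1)$-th leg, which ascends, at height $e-\Delta_j+\frac12$. These heights lie above $1$ and below every $\rho_i$. Join the points from left to right by straight segments. Each segment crosses at most $4CD$ strands.

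The first edge of the rope crosses $e$ strands. The edge containing the $j$-th cap, of group $i$, crosses
\[
(\rho_i-e+\Delta_{j-1})+(\rho_i-e-\Delta_j)=2(\rho_0-e)
\]
strands. The edge containing the $j$-th cup crosses $(e+\Delta_j)+(e-\Delta_j)=2e$ strands. The last edge crosses $W-e+\Delta_C$ strands, and $\Delta_C\leq2b-2C\rho_0$ by~\eqref{eq:ineq}.

Finally, draw each tether vertically from a point of the crossbar at a non-integer height, and stop just beyond the strand of $P_i$ or of $Q$. Use its last crossing as the waypoint. No edge is crossed more often than it has gates, so Lemma~\ref{lem:fence} applies.
\end{proof}

\section{The lower bound in the number of terminals}\label{sec:k}

In Subsection~\ref{sub:digit} we compress a formula into a short system of equations on long numbers. In Subsection~\ref{sub:red} we represent each number by the rank of one strand. The two steps are combined in Subsection~\ref{sub:final}.

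\subsection{Digit systems}\label{sub:digit}
Let
\[
K_d=\Big\{\sum_{j=0}^{d-1}a_j10^j:\ a_0,\dots,a_{d-1}\in\{0,1,2\}\Big\}.
\]
A \emph{digit system of length $d$} is a system of equations $\sum_i c_ix_i=b$ whose unknowns range over $K_d$. The right sides are integers, and the coefficients are positive integers not exceeding $10^{2d}$. The \emph{size} of the system is the total number of terms $c_ix_i$ in its equations.

\begin{lemma}\label{lem:digit}
Let $\varphi$ be a $3$-CNF formula with $N\geq2$ clauses, and let $d\leq N$ be a power of two. In polynomial time one can construct a digit system of length $d$ and size $O((N/d)\log N)$ that is solvable if and only if $\varphi$ is satisfiable.
\end{lemma}

\begin{proof}
By repeating clauses and adding unused variables, we may assume that $\varphi$ has $N'$ variables and $N'$ clauses, where $N'$ is a power of two and $N\leq N'\leq6N$. Consider a binary string $z$ made of eight arrays $z_1,\dots,z_8$ with $N'$ cells each. The cells $z_1(j),z_2(j)$ stand for the two literals of the $j$-th variable. The cells $z_3(j),z_4(j),z_5(j)$ stand for the literals of the $j$-th clause. Let $\pi$ cyclically permute the cells standing for each literal, and fix the remaining cells. Then $\varphi$ is satisfiable if and only if some $z$ is invariant under $\pi$ and satisfies
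\begin{equation}\label{eq:local}
z_1(j)+z_2(j)=1,\qquad z_3(j)+\dots+z_7(j)=3\qquad\text{for all }j.
\end{equation}
The array $z_8$ only makes the length a power of two.

Write $\pi$ as a product of $O(\log N)$ stages, by Proposition~\ref{prop:benes}. Introduce one more binary string between each two consecutive stages. Invariance under $\pi$ means that each stage maps one string to the next, where the first and the last string are both $z$. Cut every string into blocks of $d$ consecutive cells, and read each block as a decimal number. These numbers are unknowns of the system.

For an unknown $x$ and a set $A\subseteq\{0,\dots,d-1\}$, we can introduce a new unknown $\overline x$ and the equation
\begin{equation}\label{eq:mask}
x+\overline x=\sum_{j\in A}10^j .
\end{equation}
No carries occur. So this equation can be satisfied exactly when all digits of $x$ are $0$ or $1$ and vanish outside $A$. We impose it on every block, with $A=\{0,\dots,d-1\}$. Again because no carries occur, \eqref{eq:local} amounts to $O(N/d)$ equations between blocks, with at most five terms each.

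Consider now one stage. The cells of a block $x$ fall into at most three classes: those that are fixed, those that move up, and those that move down. All cells of a class $A$ go to the same block. Their position within the block changes by the same amount $\delta(A)$, where $|\delta(A)|<d$. Introduce an unknown $x_A$, restricted by~\eqref{eq:mask} to the positions of $A$. For each block $x$ of the old string and each block $y$ of the new string, we impose
\[
x=\sum_{A\text{ in }x}x_A,\qquad\qquad 10^d\,y=\sum_{A\text{ sent to }y}10^{d+\delta(A)}x_A .
\]
These equations say exactly that the stage maps the old string to the new one. They have $O(N/d)$ terms in total. To obtain positive coefficients, substitute for each $x_A$ its expression in terms of $\overline{x_A}$ given by~\eqref{eq:mask}. Summing over the stages gives the stated size.
\end{proof}

\subsection{From digits to paths}\label{sub:red}

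\begin{lemma}\label{lem:red}
Given a digit system of length $d$ and size $T$, one can construct in time $2^{O(d)}T^{O(1)}$ an equivalent instance of \PDP{} with $O(d+T)$ requests.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_m$ be the unknowns, where $m\leq T$. Let $C\leq10^{2d}T$ be the largest sum of the coefficients of an equation. Put
\[
M=4mC+2,\qquad D=10^dM,\qquad J=\sum_{j=0}^{d-1}10^j .
\]
Let $q$ be the least integer with $3^q-1\geq43C^2D$. Then $q=O(d+\log T)$. We start with a window of width $0$ and proceed in four steps.

\SP\noindent\emph{Step 1: the bundle.}
Insert requests $Z_1,\dots,Z_m$, from bottom to top. Create $3^q-1$ strands below them and as many above them, using $2q$ folds. Call the strand of $Z_1$ \emph{central}. The \emph{position} of a strand is its rank minus the rank of the central strand.

\SP\noindent\emph{Step 2: the digits.}
For $j=0,\dots,d-1$, fold the strands whose positions $p$ satisfy $|p|<10^jM/2$. Take the middle copy of the central strand as the new central strand. By Lemma~\ref{lem:fold}, a folded strand in position $p$ gives three strands, in positions
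\[
p-10^jM,\qquad -p,\qquad p+10^jM .
\]
By induction, just before fold $j$ the strands of $Z_i$ are indexed by the vectors $(\varepsilon_0,\dots,\varepsilon_{j-1})\in\{-1,0,1\}^j$, and their positions are of the form $\pm(i-1)+M\sum_{l<j}\varepsilon_l10^l$. All of them take part in fold $j$, because $m+10^jM/9<10^jM/2$. Thus at the end $Z_i$ has exactly one strand for each $x\in K_d$, and its position is $M(x-J)\pm(i-1)$. Let $\rho_0$ be the rank of the central strand at this moment.

\SP\noindent\emph{Step 3: the unknowns.}
For $i=1,\dots,m$, make a floating insertion of a request $P_i$ attached to $Z_i$. Then insert a request $Q$ at the bottom and a request $Q'$ at the top. Apart from $Q'$, there are $m+1$ insertions in this step, and each raises any rank by at most one. By Lemma~\ref{lem:float}, in every solution the final rank of $P_i$ has the form
\begin{equation}\label{eq:rank}
\rho_i=\rho_0+M(x_i-J)+\theta_i,\qquad x_i\in K_d,\quad|\theta_i|\leq2m .
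\end{equation}
By the same lemma, every vector $(x_1,\dots,x_m)\in K_d^m$ can be realized in this way. Note that $|\rho_i-\rho_0|\leq D$, and that the final width $W$ satisfies $43C^2D\leq\rho_0\leq W-43C^2D$.

\SP\noindent\emph{Step 4: the equations.}
Consider an equation $\sum c_ix_i=b$, and put $b'=Mb+(\rho_0-MJ)\sum c_i$. By~\eqref{eq:rank},
\[
\sum c_i\rho_i-b'=M\Big(\sum c_ix_i-b\Big)+\sum c_i\theta_i ,
\]
and the last sum has absolute value at most $2mC<M/2$. So the equation holds if and only if
\[
b'-M/2\ \leq\ \sum c_i\rho_i\ \leq\ b'+M/2 .
\]
Split the innermost window into two windows per equation, and fill them with the gadgets of Lemma~\ref{lem:rope} for these inequalities. The resulting instance has a solution if and only if the digit system has one.

\SP
We have used $2m+4q+2d+2$ requests and $m+4T$ waypoints, which is $O(d+T)$ in total. Every window has width $O(C^2D)=2^{O(d)}T^{O(1)}$, and every gadget is built in time polynomial in $C$ and its width. Lemma~\ref{lem:way} completes the proof.
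\end{proof}

\subsection{The lower bound}\label{sub:final}
It remains to balance the length of the numbers against the size of the system.

\begin{thm}\label{thm:k}
Unless the ETH fails, \PDP{} with $k$ requests on $n$ vertices cannot be solved in time $2^{o(k^2/\log k)}\,n^{o(k/\log k)}$. In particular, it cannot be solved in time $2^{o(k^2/\log k)}\,n^{O(1)}$.
\end{thm}

\begin{proof}
Let $\varphi$ be a $3$-CNF formula with $N$ clauses, where $N$ is large. Let $d$ be the power of two with $\sqrt{N\log N}\leq d<2\sqrt{N\log N}$. Lemma~\ref{lem:digit} gives a digit system of length $d$ and size $O(d)$. Lemma~\ref{lem:red} transforms it, in time $2^{O(d)}$, into an equivalent instance with $k=O(d)$ and $n=2^{O(d)}$. An algorithm as in the statement would therefore decide whether $\varphi$ is satisfiable in time $2^{o(d^2/\log d)}=2^{o(N)}$.
\end{proof}

\section{The lower bound in the pathwidth}\label{sec:w}

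In this section terminals are plentiful, but windows must be narrow. We store a permutation of $[\kappa]$ as the order of $\kappa$ strands, and test it against one constraint at a time.

\begin{lemma}\label{lem:test}
Consider a window of width $\kappa$ whose word is an arbitrary ordering of requests $P_1,\dots,P_\kappa$, and write $r_i$ for the rank of $P_i$. For all $i,j,a,b\in[\kappa]$, the window can be filled with a plane graph on $O(\kappa^2)$ vertices, with new requests and waypoints, so that the strands and the new requests can be routed if and only if $(r_i,r_j)\neq(a,b)$. No strand of $P_1,\dots,P_\kappa$ is folded.
\end{lemma}

\begin{proof}
Put $L=2\kappa+2$. Above the given strands we create five consecutive groups of strands. For group $l$, insert $L-1$ new requests, and call the middle one $Z_l$. Fold these $L-1$ strands. By Lemma~\ref{lem:fold}, $Z_l$ now has three strands, whose consecutive ranks differ by $L$. Make a floating insertion of a request $Y_l$ attached to $Z_l$.

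Each group ends up with exactly $3L$ strands. By Lemma~\ref{lem:float}, the rank of $Y_l$ is a known constant plus
\[
y_l=\varepsilon_lL+\eta_l,\qquad \varepsilon_l\in\{-1,0,1\},\quad\eta_l\in\{0,1\},
\]
and all these values can be realized independently for $l=1,\dots,5$.

Put $D=\kappa+15L$. Insert $387D$ new requests below all the strands and as many above them. Let $Q$ and $Q'$ be the outermost ones, and put $\rho_0=387D+1$. Since $387=43\cdot 3^2$, Lemma~\ref{lem:rope} applies to any inequality with $C\leq3$ among the ranks of $P_i$, $P_j$, and the $Y_l$. Split the innermost window into six, and impose
\begin{align*}
r_i+y_1&\leq a-1+L, & r_j+y_2&\leq b-1+L, & y_1+y_2+y_5&\geq L,\\
r_i+y_3&\geq a+2-L, & r_j+y_4&\geq b+2-L, & y_3+y_4+y_5&\leq 1 .
\end{align*}

Suppose that these inequalities hold. If $\varepsilon_5\leq0$, the last inequality of the first row gives $\varepsilon_1=1$ or $\varepsilon_2=1$, and then $r_i<a$ or $r_j<b$. If $\varepsilon_5=1$, the last inequality of the second row gives $\varepsilon_3=-1$ or $\varepsilon_4=-1$, and then $r_i>a$ or $r_j>b$.

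Conversely, if $r_i<a$, take $y_1=L$. If $r_i>a$, take $y_3=1-L$ and $y_5=L$. In both cases set the other $y_l$ to $0$; all six inequalities then hold. The case $r_j\neq b$ is symmetric.

There are $O(\kappa)$ insertions, folds, and splittings, with $O(\kappa)$ vertices each. There are also five floating insertions and six ropes, with $O(\kappa^2)$ vertices each. This gives the stated size.
\end{proof}

\begin{thm}\label{thm:w}
Unless the ETH fails, \PDP{} cannot be solved in time $2^{o(w\log w)}n^{O(1)}$ on $n$-vertex graphs of pathwidth $w$. The same holds for treewidth and for branchwidth.
\end{thm}

\begin{proof}
Let $F$ be a graph on $[\kappa]\times[\kappa]$ with at least one edge. Starting with a window of width $0$, make floating insertions of requests $P_1,\dots,P_\kappa$. By Lemma~\ref{lem:float}, the possible words of the innermost window are exactly the orderings of these requests. Split this window into one window for each edge $\{(i,a),(j,b)\}$ of $F$, and fill each as in Lemma~\ref{lem:test}. In a solution, all these windows have the same word. So the instance is solvable if and only if $\{(i,r_i):i\in[\kappa]\}$ is independent in $F$ for some permutation $(r_1,\dots,r_\kappa)$.

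From left to right, the graph is a chain of planar pieces: the $\kappa$ left rectangles of the floating insertions, the windows of the edges of $F$, and the $\kappa$ right rectangles. Each piece has $O(\kappa^2)$ vertices, and hence pathwidth $O(\kappa)$. Consecutive pieces share at most $\kappa$ ports, and other pieces are disjoint. Add the ports of each piece to all its bags and concatenate the decompositions. This gives a path decomposition of width $O(\kappa)$.

After applying Lemma~\ref{lem:way}, we have an instance of \PDP{} with $n=O(\kappa^6)$ and $w=O(\kappa)$, built in polynomial time. The result follows from Proposition~\ref{prop:LMS}.
\end{proof}

\SP
\paragraph{\textbf{Further research.}}
A factor $\log k$ in the exponent separates Theorem~\ref{thm:k} from the algorithms of~\cite{LMPSZ,COO}. It is lost only in Lemma~\ref{lem:digit}. A digit system of length and size $O(k)$ is described by $O(k^2)$ bits, whereas a formula with $N$ clauses takes $\Theta(N\log N)$ bits to write down. By Lemma~\ref{lem:red}, a $2^{\Omega(k^2)}$ lower bound for such systems would close the gap. Another approach is to store large tables in the numbers of gates of a fence.

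Our instances have many terminals away from the outer face, while in the setting of~\cite{RSTenum} all points lie on a fixed number of boundary components. It would be interesting to determine the optimal running time in terms of $k$, the genus, and the number of faces that contain terminals.

\end{document}
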